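\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\newtheorem*{halveagain}{Theorem~\ref{thm:halve}}

\newcommand{\OPT}{\ensuremath{\mathrm{OPT}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\APX}{\ensuremath{\mathsf{APX}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{$k$-Arc-Connectivity: A $(1+O(k^{-1/11}))$-Approximation by Repeated Halving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$-arc-connected spanning multi-subgraph problem asks, given a directed graph with arc costs, for a cheapest multiset of arcs containing $k$ arc-disjoint paths from every vertex to every other. Its undirected counterpart has a $(1+O(1/k))$-approximation algorithm, as Pritchard conjectured, while the classical guarantee for directed graphs is $2$. We give a deterministic polynomial-time algorithm whose output costs at most $1+O(k^{-1/11})$ times the optimum of the natural linear programming (LP) relaxation. Thus the approximation ratio and the integrality gap tend to $1$ at a rate which is polynomial in $k$ and independent of the graph. The algorithm scales up an LP solution and then halves it repeatedly. The main work is a halving theorem: in a directed metric, a $2k$-arc-connected digraph can be traded for a $k$-arc-connected one of almost half the cost.
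\end{abstract}

\section{Introduction}
An instance of the \emph{$k$-arc-connected spanning subgraph problem} ($k$-ACSS) is a digraph $(V,E)$ with nonnegative arc costs $c$. A solution is a set of arcs which enters every set $\varnothing\neq S\subsetneq V$ at least $k$ times, and we want the cheapest one. By Menger's theorem, such a network stays strongly connected after any $k-1$ of its one-way links fail. In the \emph{$k$-arc-connected spanning multi-subgraph problem} ($k$-ACSM), an arc may be bought any number of times and we pay for each copy. The undirected versions are known as $k$-ECSS and $k$-ECSM.

For $k=1$ both directed problems ask for a cheapest strongly connected spanning subgraph, which is already \NP-hard. We therefore look for \emph{$\alpha$-approximation algorithms}, which run in polynomial time and come within a factor $\alpha$ of the optimum. We measure them against the cut relaxation
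\begin{equation}\label{eq:lp}\tag{$\mathcal{A}_k$}
\min\Big\{\sum_{e\in E}c_ex_e \;:\; x\in\R^E_{+},\quad x(\delta^{\mathrm{in}}(S))\ge k\ \ \forall\,\varnothing\neq S\subsetneq V\Big\},
\end{equation}
where $\delta^{\mathrm{in}}(S)$ is the set of arcs entering $S$.

We begin with what is known for undirected graphs. Pritchard~\cite{Pri10} showed that the approximability of $k$-ECSS stays bounded away from $1$ as $k$ grows, and conjectured that $k$-ECSM can be approximated within $1+O(1/k)$. Karlin, Klein, Oveis Gharan \& Zhang~\cite{KKOZ22} obtained the first ratio tending to $1$, namely $1+O(1/\sqrt k)$. Hershkowitz, Klein \& Zenklusen~\cite{HKZ24} then proved the conjecture by iterative relaxation, and the constant was improved by Nutov \& Cohen~\cite{NC25} and Kumar \& Swamy~\cite{KS25}.

For digraphs, Frederickson \& J\'aj\'a~\cite{FJ81} obtained ratio $2$ for $k=1$ by joining an in-arborescence to an out-arborescence, and their idea works for all $k$. Better ratios are known when the costs are restricted. For unit costs, Gabow et al.~\cite{GGTW09} gave ratio $1+2/k$ and Laekhanukit, Oveis Gharan \& Singh~\cite{LOS12} gave $1+1/k$; for unit costs and $k=1$, Hajiaghayi \& Yun~\cite{HY26} recently went below $3/2$. Neuwohner, Silina \& Zlatin~\cite{NSZ25} beat $2$ for directed tree augmentation with bounded cost ratio. For $k$-ACSM with general costs we know of no published ratio below $2$ for any fixed $k$. The integrality gap of \eqref{eq:lp} is at least $3/2$ when $k=1$~\cite{LOS12}.

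\subsection{Contributions}
\subsubsection{Approximating $k$-ACSM (Section~\ref{sec:reduce})}
Our main result is that directed graphs share the polynomial convergence of the undirected problem.
\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm which, for every feasible $k$-ACSM instance, outputs a solution of cost at most $(1+Ck^{-1/11})\cdot\OPT\eqref{eq:lp}$.
\end{theorem}
\noindent The number $k$ is part of the input and may be written in binary. The same bound follows for the integrality gap of \eqref{eq:lp}. We do not reach the undirected rate $1/k$, and $C$ is large, so the ratio is below $2$ only for large $k$.

The plan comes from~\cite{Pri10}. There an LP solution is scaled up to a multigraph of very high connectivity, the multigraph is split in two again and again, and the cheapest part is kept. The relative losses form a geometric series, so the number of rounds does not matter. That argument is conditional on a question of Bang-Jensen \& Yeo~\cite{BJY04} about partitioning undirected graphs. However, it needs only one cheap half in each round, and when copies are allowed this half need not be a subgraph. We prove such a statement for digraphs. A \emph{directed metric} is a function $d$ on $V\times V$ which obeys the triangle inequality, with $d(v,v)=0$ and $d(u,v)>0$ for $u\ne v$. Digraphs may have parallel arcs, and $d(G)$ is the sum of $d$ over the arcs of $G$.
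\begin{theorem}\label{thm:halve}
There is a constant $k_0$ such that the following holds for $k\ge k_0$. Given a directed metric $d$ and a $2k$-arc-connected digraph $G$ on $V$, we can deterministically find a $k$-arc-connected digraph $H$ on $V$ with $d(H)\le\frac12(1+34k^{-1/11})\,d(G)$, in time polynomial in the number of arcs of $G$ and the size of $d$.
\end{theorem}

\subsubsection{The Halving Theorem (Sections~\ref{sec:ears} and~\ref{sec:halve})}
Why not keep each arc with probability about $\frac12$? Suppose the only routes from $u$ to $w$ are $2k$ long disjoint paths, whose inner vertices have many further arcs from $w$ and to $u$. Independent sampling destroys all of these paths, so each path has to be kept or dropped whole.

Mader's construction of $k$-arc-connected digraphs~\cite{Mad74,Mad82} partitions $G$ into suitable walks, which we call \emph{ears}. It also replaces the cut constraints by one count per vertex, the number of visits by ears. If we sample ears and each count is concentrated, then the few vertices which fall short can be repaired cheaply. (Sampling followed by repair is also the scheme of~\cite{KKOZ22}.)

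The trouble is that a single ear may make most of the visits to a vertex. We deal with this in two stages. First, at a small cost, we make sure that closed subwalks of an ear are not nested deeply. Second, we sample certain closed subwalks independently of the rest of their ear. This creates random imbalances at the points where they were attached, and we cancel these along a cheap system of tours.

\subsubsection{Hardness without Copies (Section~\ref{sec:hard})}
Theorem~\ref{thm:main} cannot be extended to $k$-ACSS. This follows from a routine adaptation of the reduction in~\cite{Pri10}.
\begin{prop}\label{prop:hard}
For some constant $\eta>0$ and every $k\ge2$, approximating $k$-ACSS within $1+\eta$ is \NP-hard, already for digraphs with parallel arcs and costs in $\{0,1\}$.
\end{prop}

\section{From Halving to Approximation}\label{sec:reduce}
We first deduce the main result from Theorem~\ref{thm:halve}.
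\begin{mainagain}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm which, for every feasible $k$-ACSM instance, outputs a solution of cost at most $(1+Ck^{-1/11})\cdot\OPT\eqref{eq:lp}$.
\end{mainagain}
\begin{proof}
Let $n=|V|\ge2$ and $z=\OPT\eqref{eq:lp}$. If $z=0$, buy $k$ copies of every arc of cost zero. Otherwise pass to the complete digraph with shortest-path costs. This does not raise the LP value, and we can convert a solution back by replacing arcs with shortest paths. Then add $z/(kn)^2$ to the cost of every arc. Entries of an LP solution can be truncated at $k$, so the LP value is now at most $(1+1/k)z$. Hence we may assume that the costs form a directed metric $d$. Let $x^*\le k$ be an optimal LP solution for $d$, and reuse the name $z$ for its value.

If $k<k_0$, buy $k$ copies each of a cheapest in-arborescence and a cheapest out-arborescence with a common root. The rooted cut LP for arborescences has an integral optimum~\cite{Edm67} and $x^*/k$ is feasible for it, so we pay at most $2z$. This suffices when $C$ is large.

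Now let $k\ge k_0$, and let $t\ge0$ be least with $2^tk\ge n^4$. The digraph $G_t$ with $\lceil 2^tx^*_e\rceil$ copies of each arc $e$ is $2^tk$-arc-connected. Since $x^*$ supports a flow of value $k$ between any two vertices, all distances are at most $z/k$. Therefore
\[
d(G_t)\le 2^tz+n^2z/k\le 2^t(1+k^{-1/2})z .
\]
For $i=t-1,\dotsc,0$, apply Theorem~\ref{thm:halve} to $G_{i+1}$ to get a $2^ik$-arc-connected digraph $G_i$, and truncate its multiplicities at $2^ik$. Then
\[
d(G_0)\le(1+k^{-1/2})\,z\prod_{i\ge0}\bigl(1+34(2^ik)^{-1/11}\bigr)=\bigl(1+O(k^{-1/11})\bigr)z .
\]
If any halving takes place then $2^tk<2n^4$, so there are $O(\log n)$ rounds and each digraph has $O(n^6)$ arcs.
\end{proof}

\section{Ear Systems}\label{sec:ears}
In this section and the next, fix a directed metric $d$ and a sufficiently large $k$. Write $\rho(u,w)=d(u,w)+d(w,u)$ for the round-trip distance. Any closed walk through $u$ and $w$ costs at least $\rho(u,w)$. We use the parameters
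\begin{equation}\label{eq:par1}
g=\lceil\tfrac1{11}\log_2k\rceil,\qquad \eps=2^{-g},\qquad A=8(g+5)/\eps,\qquad s=2Ag+1,
\end{equation}
and assume $\eps\le1/20$.

\subsection{Ears}
Suppose the vertices are numbered $1,\dotsc,n$. An \emph{ear} is a sequence $P=(p_0,\dotsc,p_m)$ of vertices with the two properties below. The positions $1,\dotsc,m-1$ are \emph{interior}, and an \emph{occurrence} of $v$ is an interior position $i$ with $p_i=v$.
\begin{itemize}
\item[(E1)] Each vertex at an interior position is larger than both $p_0$ and $p_m$.
\item[(E2)] Between any two occurrences of a vertex there is an occurrence of a smaller vertex.
\end{itemize}
A \emph{step} is a pair $(i-1,i)$ of consecutive positions, and it stands for one copy of the arc $(p_{i-1},p_i)$. Each step has a \emph{length}, which is at least $d(p_{i-1},p_i)$ and equals it unless we say otherwise. For an interval of positions, a set of steps, an ear or a collection of ears, $|\cdot|$ denotes total length. Ears without interior positions are discarded, so all steps have positive length. An \emph{ear system} is a collection of ears in which each vertex other than $1$ has exactly $2k$ occurrences.

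We need two theorems of Mader. In them, arcs $(u,u)$ are allowed, and a digraph on one vertex counts as $N$-arc-connected.
\begin{fact}[Mader~\cite{Mad74,Mad82}]\label{fact:mader}
Let $G$ be an $N$-arc-connected digraph on at least two vertices, and suppose that deleting any arc destroys this property. Then some vertex $w$ has in-degree and out-degree $N$. Moreover, the arcs entering $w$ can be paired with those leaving $w$ so that replacing each pair $(u,w),(w,u')$ by $(u,u')$, and deleting $w$, gives an $N$-arc-connected digraph. The pairs can be found one at a time by maximum flow computations.
\end{fact}

\begin{lemma}\label{lem:ears}
Given a $2k$-arc-connected digraph $G$, we can find a numbering of $V$ and an ear system of length at most $d(G)$.
\end{lemma}
\begin{proof}
We show by induction that the arcs of $G$ can be partitioned into the ears of an ear system, keeping ears without interior positions until the end. If there is one vertex, each arc is an ear by itself. If some arc can be deleted without losing $2k$-arc-connectivity, make it an ear by itself and use induction. Otherwise remove a vertex $w$ by Fact~\ref{fact:mader} and use induction. Give $w$ the largest number and reinsert it in the middle of each of the $2k$ new arcs. Each occurrence of $w$ is adjacent to smaller vertices on both sides, so (E1) and (E2) still hold.
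\end{proof}

\subsection{Taming the Ears}
By (E2), the smallest vertex in an interval of interior positions occurs there only once. Its position is the \emph{root} of the interval. A \emph{loop at $v$} is an interval $L=[a,b]$ whose ends $a<b$ are occurrences of $v$, and it is \emph{elementary} if these occurrences are consecutive. If $r$ is its root, we put $\rho(L)=\rho(v,p_r)$. The \emph{scale} of $L$ is the number $\tau\in\{2^i:i\in\mathbb Z\}$ with $\tau/2<|L|\le\tau$.

A loop is \emph{wasteful} if $\rho(L)\le\eps|L|$, and an ear is \emph{lean} if it has no wasteful loop. A \emph{tower of height $t$} is a sequence of loops $L_1\subset\dots\subset L_t$ with $|L_{i+1}|\ge2|L_i|$ for all $i$. The loops of a tower have different scales. An ear is \emph{tame} if it is lean and has no tower of height $s$.

In a lean ear, an average step lies in loops of only a few scales. We prove this in Appendix~\ref{app:pack}.
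\begin{lemma}\label{lem:pack}
Let $J$ be an interval of a lean ear, and let $U_\tau(J)$ be the set of steps that lie in some loop $L\subseteq J$ of scale $\tau$. Then $\sum_\tau|U_\tau(J)|\le A|J|$.
\end{lemma}

Iterating this bound, as in the John--Nirenberg inequality~\cite{JN61}, gives exponential decay. Let $B_t$ be the union of the innermost loops of all towers of height $t$, viewed as a union of real intervals.
\begin{lemma}\label{lem:deep}
In a lean ear $P$ we have $|B_s|\le\eps|P|$.
\end{lemma}
\begin{proof}
Take a tower $L_1\subset\dots\subset L_{t+2A}$. The loop $L_{2A+1}$ lies in a connected component $J$ of $B_t$, so every step of $L_1$ lies in at least $2A$ of the sets $U_\tau(J)$. Applying Lemma~\ref{lem:pack} to each component gives $|B_{t+2A}|\le|B_t|/2$. Hence $|B_s|\le2^{-g}|B_1|\le\eps|P|$.
\end{proof}

We remove wasteful and deeply nested loops by the following operation. To \emph{excise} an interval $I=[a,b]$ of interior positions, with root $r$ and $u=p_r$, replace the ear by
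\[
(p_0,\dotsc,p_{a-1},u,p_{b+1},\dotsc,p_m),\qquad (u,p_a,\dotsc,p_{r-1},u),\qquad (u,p_{r+1},\dotsc,p_b,u).
\]
The first is the \emph{main ear} and the other two are \emph{side ears}. All three satisfy (E1), and the side ears inherit (E2). So does the main ear: if two of its occurrences were separated by a smaller vertex of $I$, then they are separated by $u$. Each old occurrence appears in exactly one new ear, so excision preserves ear systems. The side ears have total length at most
\begin{equation}\label{eq:side}
|I|+d(u,p_a)+d(p_b,u).
\end{equation}
Paying for a shortcut when it is much cheaper than what it bypasses is in the spirit of the reducible sets of Svensson, Tarnawski \& V\'egh~\cite{STV20}.

\begin{lemma}\label{lem:tame}
By excisions, an ear $P$ can be replaced in polynomial time with tame ears of total length at most $(1+10\eps)|P|$.
\end{lemma}
\begin{proof}
We use induction on the number of interior positions.

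First, while the main ear has a wasteful loop, excise an inclusion-minimal one, $L$. By minimality the side ears are lean. They have length at most $|L|+\rho(L)$, and the main ear gets shorter by at least $|L|-\rho(L)\ge(1-\eps)|L|$. So the excised loops have total length at most $|P|/(1-\eps)$, and each excision adds at most $2\eps|L|$ to the total. We end with lean ears of total length at most $(1+3\eps)|P|$.

Second, in each of these ears $P'$, excise every component $I$ of $B_s$. Give each step of the main ear the total length of the steps it replaces, so the main ear still has length $|P'|$. The arcs of a component $I$ form a connected union of closed walks, so any two of its vertices are at distance at most $|I|$. By \eqref{eq:side} and Lemma~\ref{lem:deep}, the side ears have total length at most $3\eps|P'|$. They have fewer interior positions than $P$, and we tame them by induction.

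We claim the main ear is tame. Each of its loops $[a,b]$ is a loop of $P'$ with the same length. It also has the same root. Indeed, suppose its root in $P'$ was removed with a component $I$. Then the root of $I$ holds a smaller vertex and so lies outside $[a,b]$. Hence $I$ contains $a$ or $b$, and that position would have been removed too. So the main ear is lean. A tower of height $s$ in it would be a tower in $P'$, whose innermost loop lies in one component of $B_s$. This is impossible, since only one position of each component remains.

The total length is at most $(1+3\eps)\bigl(1+3\eps(1+10\eps)\bigr)|P|\le(1+10\eps)|P|$. The set $B_s$ can be found by dynamic programming over the loops. Each excision increases the number of ears and preserves the number of occurrences, so there are at most as many excisions as occurrences.
\end{proof}

From now on, $\cE$ is an ear system of tame ears with $|\cE|\le(1+10\eps)\,d(G)$.

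\subsection{Passes and Repair Arcs}
Let $i$ be an occurrence of $v$. Let $b$ be the previous occurrence of $v$ on the same ear, or $b=0$ if there is none, and call $[b,i]$ the \emph{lead-in} of $i$. Let $r$ be its root, where we take $r=0$ if $b=0$. In both cases $p_r$ is the unique smallest vertex of the lead-in, and $p_r<v$. The interval $[r,i]$ is a \emph{pass} of $v$. Each $v\ne1$ has $2k$ passes, and no two of them share a step.

So a set $S\not\ni1$ is entered by all $2k$ passes of its smallest vertex. If sampling treats that vertex badly, we will give it $k$ copies of an arc from outside $S$. To make these arcs cheap, we change the order of the vertices.

\begin{lemma}\label{lem:repair}
We can find a linear order $\prec$ on $V$ starting with $1$, and a vertex $\pi(v)\prec v$ for each $v\ne1$, such that every pass of $v$ starts at a vertex $u\prec v$, and
\[
\sum_{v\ne1}d(\pi(v),v)\le(s/\eps)\,|\cE| .
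\]
\end{lemma}
\begin{proof}
Let $\theta(v)<v$ be the largest vertex at which a pass of $v$ starts, and \emph{mark} the last position of one such pass. Order the vertices other than $1$ by increasing $\theta$, breaking ties by the ear and then by the position of the mark. Every $u\le\theta(v)$ has $u=1$ or $\theta(u)<\theta(v)$, so $u\prec v$.

Let $[r,i]$ be the marked pass of $v$. Let $j$ be the last position in $[r,i-1]$ which either equals $r$, or is marked and has $\theta(p_j)\le\theta(v)$. Put $\pi(v)=p_j$, and note that $\pi(v)\prec v$ in both cases. Call $[j,i]$ the \emph{stretch} of $v$. Its length is at least $d(\pi(v),v)$, so it is enough to show that a step lies in at most $s/\eps$ stretches.

Suppose a step lies in stretches ending at $i_1<\dots<i_t$. Let $L_a=[b_a,i_a]$ be the lead-in of $i_a$ and let $r_a$ be its root, so that $p_{r_a}=\theta(p_{i_a})$. For $a<t$, the marked position $i_a$ is strictly inside the stretch ending at $i_{a+1}$, and therefore $p_{r_a}>p_{r_{a+1}}$. Thus $r_{a+1}\notin L_a$. As $r_{a+1}<i_a$, we get $b_{a+1}\le r_{a+1}<b_a$. So $L_a$ is a loop which lies in $L_{a+1}$ and avoids its root.

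For $a\le t-2$, deleting $L_a$ from the loop $L_{a+1}$ leaves a closed walk through the end and the root of $L_{a+1}$. Since the ear is lean, $|L_{a+1}|-|L_a|\ge\rho(L_{a+1})>\eps|L_{a+1}|$. Now $(1-\eps)^{1/\eps}<\frac12$, so taking every $(1/\eps)$-th loop of $L_1,\dotsc,L_{t-1}$ gives a tower. Hence $t-1\le(s-1)/\eps$.
\end{proof}

\section{The Halving Theorem}\label{sec:halve}
We now divide $\cE$ into blocks that can be sampled independently. Three more parameters are needed:
\begin{equation}\label{eq:par2}
\kappa=sg\lceil\sqrt k\,\rceil,\qquad \beta=\frac{\eps}{\kappa A},\qquad h=g^2/\beta .
\end{equation}
Up to polylogarithmic factors, $A$ and $s$ are $k^{1/11}$, $\kappa$ is $k^{13/22}$, and $hs$ is $k^{19/22}$. On the other hand $\eps k=\Theta(k^{20/22})$. So for large $k$,
\begin{equation}\label{eq:small}
\kappa\le\eps k\qquad\text{and}\qquad 174\,hs\le\eps k .
\end{equation}

\subsection{Clusters}
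We will use a standard property of intervals. If a family of intervals is minimal subject to covering a given set of steps, then sorting it by left ends and taking alternate members splits it into two families, each consisting of step-disjoint intervals.

For each ear $P$ and scale $\tau$, choose a minimal family of loops of scale $\tau$ covering $U_\tau(P)$. Let $\cF$ consist of all the chosen loops. By Lemma~\ref{lem:pack}, their total length is at most $2A|\cE|$.

Sample each member of $\cF$ independently with probability $\beta$. Let $R$ be the digraph on $V$ formed by the sampled closed walks, with multiplicities added. Its connected components, including isolated vertices, are the \emph{clusters}. The \emph{reach} $\lambda(v)$ is twice the length of the longest sampled loop in the cluster of $v$, or $0$ if there is none. While two vertices $u,w$ in different clusters have $\rho(u,w)\le\min\{\lambda(u),\lambda(w)\}$, add the arcs $(u,w)$ and $(w,u)$ to $R$, and update the clusters and reaches. This follows the sample-and-augment method for rent-or-buy problems~\cite{GKPR07}. At the end,
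\begin{equation}\label{eq:close}
\rho(u,w)\le\min\{\lambda(u),\lambda(w)\}\quad\Longrightarrow\quad u\text{ and }w\text{ are in the same cluster.}
\end{equation}
Each cluster has an Euler tour in $R$. Break ties between loop lengths in a fixed way, and charge each merger to the shorter of the longest loops of the two clusters. No loop is charged twice, so $d(R)$ is at most three times the total length of the sampled loops. Thus
\begin{equation}\label{eq:R}
\mathbf E[\kappa\, d(R)]\le6\kappa\beta A|\cE|=6\eps|\cE| .
\end{equation}

Call $v$ \emph{unlucky} if it lies on at least $h$ members of $\cF$ and none of the $h$ longest of these is sampled. Otherwise $v$ is \emph{lucky}. A vertex is unlucky with probability at most $(1-\beta)^h\le e^{-g^2}$.

\begin{lemma}\label{lem:long}
Let $v$ be lucky. Suppose every loop in a family contains an occurrence of $v$ and is longer than $\lambda(v)$, and no two of the same scale share a step. Then the family has at most $6h$ members.
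\end{lemma}
\begin{proof}
Let $Q$ be in the family and have scale $\tau$. An occurrence of $v$ in $Q$ lies in some $F\in\cF$ of scale $\tau$, and we assign $Q$ to $F$. Then $|F|>|Q|/2>\lambda(v)/2$. As $v$ is lucky, fewer than $h$ members of $\cF$ through $v$ are this long. The loops assigned to $F$ are step-disjoint, are longer than $\tau/2$, and lie in an interval of length at most $3\tau$. So there are at most six of them.
\end{proof}

\subsection{Blocks}
On each ear, divide the occurrences of each vertex $v$ into \emph{runs}, starting a new run after every elementary loop at $v$ which is longer than $\lambda(v)$. The \emph{hull} of a set of occurrences is the smallest interval containing it. If a run has at least two occurrences, the root of its hull separates it into two \emph{groups}. A run with one occurrence is a single group. A loop is \emph{eligible} if its two ends belong to the same group.

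We call the following procedure on the set of all positions of each ear.
\begin{center}\fbox{\begin{minipage}{13cm}
\textsc{Detach}$(J)$, where $J$ is an interval of positions
\begin{enumerate}\setlength{\itemsep}{0pt}
\item If $J$ contains no eligible loop, stop. Otherwise take a longest eligible loop $Q=[a,b]$ in $J$ and declare it \emph{detached}.
\item Recurse on the part of $J$ strictly before $a$ and on the part strictly after $b$.
\item Partition the positions $a+1,\dotsc,b-1$ into two intervals of length at most $|Q|/2$ each, the \emph{halves} of $Q$ (one may be empty). Recurse on both.
\end{enumerate}
\end{minipage}}\end{center}
Two detached loops are either disjoint, or one lies in a half of the other. So nested detached loops form a tower, and detached loops of the same scale are disjoint.

Each ear and each detached loop defines a \emph{block}, consisting of its steps that lie in no detached loop properly inside it. The blocks partition the steps of $\cE$. We chose longest loops first in order to get the next bound.

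\begin{lemma}\label{lem:group}
Fix a group of $v$ and a block. At most $6s$ of the elementary loops at $v$ within the hull of the group contain a step of the block.
\end{lemma}
\begin{proof}
Let $J$ be a whole ear or a half of a detached loop. Call an elementary loop of the group \emph{exposed} if it lies in $J$ but in no detached loop within $J$. We show that at most $3(s-1)$ are exposed. This proves the lemma for the block of an ear. For the block of a loop $Q$, we count the exposed loops in both halves, at most four elementary loops containing an end of $Q$, and at most one containing the step between the halves.

Follow the calls of line 2, starting from $J$, for as long as the current interval contains at least two occurrences from the group. Their hull $I$ is an eligible loop, so the loop $Q$ chosen in line 1 has $|Q|\ge|I|$. If $Q$ is disjoint from $I$, we move to the side containing $I$. Otherwise, since steps have positive length, $Q$ contains the first or the last position of $I$. We say that $Q$ \emph{bites} from the left or the right, and we move to the other side of $Q$. All but at most one of the elementary loops in $I$ lie in $Q$ or in the next interval. So the number of exposed loops is at most the number $m$ of bites.

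Let $Q_1,\dotsc,Q_m$ be the biting loops, and let $I_1\supset\dots\supset I_m$ be the hulls they bite. If $t+3\le m$, then two bites $a<b$ in $\{t,t+1,t+2\}$ come from the same side, say the left. Then $Q_b$ lies after $Q_a$ and before $I_{b+1}$, so $Q_b$ and $I_{b+1}$ are disjoint subintervals of $I_a$. Hence
\[
|I_t|\ge|I_a|\ge|Q_b|+|I_{b+1}|\ge|I_b|+|I_{b+1}|\ge2|I_{t+3}| .
\]
So $I_1,I_4,I_7,\dotsc$, read backwards, form a tower, and $m\le3(s-1)$.
\end{proof}

Consider a pass $[r,i]$ of $v$. Deleting the detached loops contained in $[r,i]$ leaves a walk from $p_r$ to $v$. This walk changes blocks only where it enters or leaves some other detached loop $[a,b]$, that is,
\[
\text{at } a, \text{ if } r<a<i<b\quad(\text{an \emph{entry}}),\qquad\text{or at } b,\text{ if } a<r<b<i\quad(\text{an \emph{exit}}).
\]
Cut the walk into \emph{pieces} at these positions. The loops it enters all contain $i$, so they form a tower, and the same holds for the loops it exits. So there are at most $2s$ pieces. A loop that is exited is disjoint from one that is entered, so all exits come before all entries, and different pieces lie in different blocks.

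\begin{lemma}\label{lem:keep}
For each lucky $v\ne1$ we can find at least $(2-\eps)k$ passes of $v$ such that
\begin{itemize}
\item[(a)] all their entries and exits are at vertices in the cluster of $v$, and
\item[(b)] each block contains at most $14s$ of their pieces.
\end{itemize}
\end{lemma}
\begin{proof}
We discard passes by two rules.

First, discard each pass that enters a detached loop longer than $\lambda(v)$. Such a loop contains an occurrence of $v$, and only one pass of $v$ can enter it. By Lemma~\ref{lem:long} we lose at most $6h$ passes.

Second, consider each ear on which $v$ has more than one run, and each group of $v$ on that ear. The \emph{top block} of the group is the block of the smallest detached loop containing its hull, or the block of the ear if there is no such loop. Discard the pass ending at the first occurrence in the group, and every pass ending in the group that has a piece in the top block. By Lemma~\ref{lem:long}, at most $6h$ elementary loops at $v$ are longer than $\lambda(v)$. So this rule concerns at most $12h$ runs, or $24h$ groups. By Lemma~\ref{lem:group}, each of them loses at most $6s+1\le7s$ passes. Altogether we lose at most $174hs\le\eps k$ passes, by \eqref{eq:small}.

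For (a), let $[r,i]$ be a remaining pass. Suppose it enters a loop $Q$ at a vertex $y$. As $Q$ is eligible, $i$ lies in an elementary loop at $y$ which is part of $Q$ and has length at most $\lambda(y)$. Also $|Q|\le\lambda(v)$ by the first rule. So $\rho(y,v)\le\min\{\lambda(y),\lambda(v)\}$, and \eqref{eq:close} applies.

Suppose instead that the pass exits a loop $Q=[a,b]$ at $y$. Then $r>0$, so the lead-in $L$ of $i$ is an elementary loop at $v$. We have $|L|\le\lambda(v)$, since otherwise $i$ would start a new run and the second rule would discard the pass. As $b\in L$, we get $\rho(y,v)\le\lambda(v)$. Let $Z\supseteq Q$ be the hull of the run of $y$ containing $a$ and $b$. If $Z\subseteq L$, then $r$, being the root of $L$ and lying in $Z$, is the root of $Z$. But then $a$ and $b$ are in different groups, although $Q$ is eligible. So $Z$ contains an end of $L$. This puts $v$ on an elementary loop at $y$ of length at most $\lambda(y)$, and \eqref{eq:close} applies again.

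For (b), each group contributes at most $7s$ pieces to a block by Lemma~\ref{lem:group}, so it is enough to show that at most two groups contribute. This is clear if $v$ has only one run on the ear. Otherwise, let $Q$ be the loop or ear defining the block. The remaining passes of a contributing group lie in its hull $I$, so $I$ contains a step of the block. If $I\subseteq Q$, this makes it the top block of the group, which the second rule excludes. So $I$ contains an end of $Q$. The hulls of the groups of $v$ are disjoint, so at most two of them do this.
\end{proof}

\subsection{Sampling the Blocks}
\begin{halveagain}
There is a constant $k_0$ such that the following holds for $k\ge k_0$. Given a directed metric $d$ and a $2k$-arc-connected digraph $G$ on $V$, we can deterministically find a $k$-arc-connected digraph $H$ on $V$ with $d(H)\le\frac12(1+34k^{-1/11})\,d(G)$, in time polynomial in the number of arcs of $G$ and the size of $d$.
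\end{halveagain}
\begin{proof}
Construct $\cE$, $R$ and the blocks as above. Then choose each block independently with probability $q=\frac12+\eps$. The digraph $H$ consists of the arcs of the chosen blocks, $\kappa$ copies of $R$, and the repair arcs defined next.

Fix a lucky vertex $v\ne1$ with cluster $K$, and consider the pieces of the passes given by Lemma~\ref{lem:keep}. For a piece $f$ going from $u$ to $w$, and a set $T\subseteq V$, define
\[
\Delta_f(T)=\begin{cases}\mathbf 1[w\in T]&\text{if $f$ is the first piece of its pass,}\\ \mathbf 1[w\in T]-\mathbf 1[u\in T]&\text{otherwise.}\end{cases}
\]
Let $X_f$ indicate that the block containing $f$ is chosen, and put $Y(T)=\sum_f(X_f-q)\Delta_f(T)$. The function $Y$ is additive over disjoint sets, and $Y(T)=Y(T\cap K)$ by Lemma~\ref{lem:keep}(a). List the vertices of $K$ in order of first appearance on its Euler tour. We say $v$ is \emph{good} if $|Y(T)|\le\kappa/3$ for every prefix $T$ of this list. Unlucky vertices are not good. For each $v\ne1$ that is not good, add $k$ copies of the arc $(\pi(v),v)$ from Lemma~\ref{lem:repair}.

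The definitions of tame ears, clusters, groups and blocks are symmetric under reversing all arcs. So we can repeat the previous paragraph for the reversed ears, with the same chosen blocks. We add the resulting repair arcs as well.

\medskip\noindent\emph{Connectivity.} By this symmetry, it is enough to show that $H$ enters every nonempty set $S\not\ni1$ at least $k$ times. Let $v$ be the $\prec$-first vertex of $S$. If $v$ is not good, its $k$ repair arcs enter $S$. So let $v$ be good. All its passes start outside $S$. Hence each piece $f$ enters $S$ at least $\Delta_f(S)$ times, and the numbers $\Delta_f(S)$ sum to $1$ along each pass. The pieces are step-disjoint, so the number of arcs of chosen blocks entering $S$ is at least
\[
\sum_fX_f\Delta_f(S)\ \ge\ q(2-\eps)k+Y(S\cap K)\ \ge\ (1+\eps)k+Y(S\cap K).
\]
If $K\subseteq S$, then $Y(S\cap K)\ge-\kappa/3$ and we are done by \eqref{eq:small}. Otherwise, read the list of $K$ cyclically and suppose $S\cap K$ consists of $t$ maximal intervals. The indicator of each is a signed sum of the indicators of at most three prefixes, so $Y(S\cap K)\ge-t\kappa$. But the Euler tour of $K$ enters $S$ at least $t$ times, so the copies of $R$ supply the missing $t\kappa$ arcs.

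\medskip\noindent\emph{Cost.} Condition on the sample from $\cF$, and let $v$ be lucky. There are at most $4ks$ pieces. For a fixed prefix $T$, collect the terms of $Y(T)$ by blocks. By Lemma~\ref{lem:keep}(b), each coefficient has absolute value at most $14s$, so their squares sum to at most $56ks^2$. Hoeffding's inequality gives
\[
\Pr\bigl[|Y(T)|>\kappa/3\bigr]\le2\exp\Bigl(-\frac{2(\kappa/3)^2}{56ks^2}\Bigr)\le2e^{-g^2/252}.
\]
Only prefixes ending at the last vertex of some piece need to be checked, and there are at most $4ks$ of these. So each vertex fails to be good with probability at most $\delta=e^{-g^2}+8ks\,e^{-g^2/252}$. Since $g=\Theta(\log k)$, this is smaller than any fixed power of $1/k$ when $k$ is large. By Lemma~\ref{lem:repair}, the repair arcs in both directions have expected cost at most $2k\delta(s/\eps)|\cE|\le\eps|\cE|$. Together with \eqref{eq:R},
\[
\mathbf E[d(H)]\le(q+6\eps+\eps)|\cE|\le\tfrac12(1+16\eps)(1+10\eps)\,d(G)\le\tfrac12(1+34\eps)\,d(G),
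\]
and $\eps\le k^{-1/11}$.

\medskip\noindent\emph{Derandomization.} We use the method of conditional expectations twice. When sampling $\cF$, we apply it to $3\kappa$ times the total sampled length plus the repair costs of the unlucky vertices. When choosing blocks, we apply it to the total chosen length plus, for each lucky vertex, each direction and each checked prefix with $|Y(T)|>\kappa/3$, the corresponding repair cost. The sum of these two quantities is at least $d(H)$, and the estimates above bound their expectations, the second for every outcome of the first stage. The conditional probabilities are explicit in the first stage. In the second they are tail probabilities of sums of independent integers of polynomial size, which we compute by dynamic programming.
\end{proof}

\subsection{Discussion}
We have not tried to optimize the exponent, although changing $g$ in \eqref{eq:par1} gives any exponent below $1/10$. Independent sampling causes fluctuations of order $\sqrt k$, so going past $1/2$ will take a different method. We expect that the undirected rate is the right one.
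\begin{conj}
The integrality gap of \eqref{eq:lp} is $1+O(1/k)$.
\end{conj}
\noindent Our digraph $H$ uses shortcuts and extra copies. So the proof also leaves open whether, as in the undirected case~\cite{HKZ24}, one can find a $(k-o(k))$-arc-connected \emph{subgraph} costing no more than an optimal solution of $k$-ACSS.

\section{Hardness without Copies (Proof of Proposition~\ref{prop:hard})}\label{sec:hard}
We reduce from the following problem, which is \APX-hard~\cite{NSZ25}. For an arc $e=(u,v)$ of an oriented tree $T$, let $S_e$ be the vertex set of the component of $T-e$ containing $u$.
\begin{center}\fbox{\begin{minipage}{12cm}
\textsc{Directed Tree Augmentation}\\
Input: An oriented tree $T$ on $V$ and a set $X\subseteq V\times V$ of links.\\
Task: Find a smallest set of links which enters $S_e$ for every arc $e$ of $T$.
\end{minipage}}\end{center}
\begin{proof}[Proof of Proposition~\ref{prop:hard}]
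For each arc $(u,v)$ of $T$, take $k$ arcs $(u,v)$ and $k-1$ arcs $(v,u)$, all of cost $0$. Add each link at cost $1$. We may assume that a solution of this $k$-ACSS instance contains all arcs of cost $0$. If a set is crossed by two or more edges of the tree, these arcs enter it at least $2(k-1)\ge k$ times. They enter each $V\setminus S_e$ exactly $k$ times and each $S_e$ exactly $k-1$ times. So a set of links completes a solution exactly when it is feasible for the augmentation instance, and the costs agree.
\end{proof}

\appendix
\section{Loops at Many Scales (Proof of Lemma~\ref{lem:pack})}\label{app:pack}
We compare the lengths of polygons inscribed in the ear at different resolutions. This device is familiar from the analyst's traveling salesman theorem, see e.g.~\cite{Oki92}. A loop which is not wasteful makes a fine polygon longer than a coarse one, and these differences telescope.

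Regard each step of $J$ as a one-way segment of its given length, added to the complete digraph on $V$. Extend $d$ to the points of these segments by taking shortest paths. Lengths are at least distances, so $d$ does not change on $V$. For $0\le t\le|J|$ let $\gamma(t)$ be the point reached after travelling a length $t$ along $J$, and let $\gamma$ be constant for $t\le0$ and for $t\ge|J|$. For $t\le t'$, the distance $d(\gamma(t),\gamma(t'))$ is at most the measure of $[t,t']\cap[0,|J|]$. Therefore
\[
\Phi(\sigma)=\frac1\sigma\int_{-\infty}^{\infty}d\bigl(\gamma(t),\gamma(t+\sigma)\bigr)\,\mathrm{d}t
\]
satisfies $0\le\Phi(\sigma)\le|J|$ for every $\sigma>0$.

Fix a scale $\tau$ and put $\sigma=\eps\tau/16$. By the property of minimal covers from Section~\ref{sec:halve}, there is a family $\mathcal L$ of step-disjoint loops of scale $\tau$ in $J$ with total length at least $|U_\tau(J)|/2$. For $t\in\R$, let $\Pi(t)$ be the length of the polygon $\gamma(t),\gamma(t+\sigma),\dotsc,\gamma(t+2\tau)$, which has $32/\eps$ sides. Let $\mathcal L(t)$ consist of the loops in $\mathcal L$ traversed entirely during $[t,t+2\tau]$. We claim that
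\begin{equation}\label{eq:poly}
\Pi(t)-d\bigl(\gamma(t),\gamma(t+2\tau)\bigr)\ \ge\ \sum_{L\in\mathcal L(t)}\bigl(\rho(L)-3\sigma\bigr)\ \ge\ \frac\eps2\sum_{L\in\mathcal L(t)}|L| .
\end{equation}
To see this, insert the two ends and the root of each $L\in\mathcal L(t)$ into the polygon, in their order along $J$. A side which receives new points is replaced by a path of length at most $\sigma$, so the polygon grows by at most $3\sigma$ per loop. The part of the new polygon between the ends of $L$ is closed and has length at least $\rho(L)$. Deleting all these parts leaves a polygon from $\gamma(t)$ to $\gamma(t+2\tau)$, which gives the first inequality. The second holds because $\rho(L)>\eps|L|$ in a lean ear, while $3\sigma<3\eps|L|/8$.

Now integrate \eqref{eq:poly} over $t$. The left side gives $2\tau(\Phi(\sigma)-\Phi(2\tau))$. Each $L\in\mathcal L$ belongs to $\mathcal L(t)$ for a set of $t$ of measure $2\tau-|L|\ge\tau$, so the right side gives at least $\eps\tau|U_\tau(J)|/4$. With $\tau=2^i$ and $\eps=2^{-g}$, this says
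\[
|U_{2^i}(J)|\le\frac8\eps\Bigl(\Phi(2^{i-g-4})-\Phi(2^{i+1})\Bigr).
\]
Sum over a finite range of consecutive $i$ which includes the scales of all loops in $J$. At most $g+5$ positive terms are left after cancellation, and each is at most $|J|$. Hence $\sum_\tau|U_\tau(J)|\le8(g+5)|J|/\eps=A|J|$. \qed

\end{document}
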